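\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Sk}{\mathfrak{S}_\kappa}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\msh}{\mu\mathrm{sh}}
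\newcommand{\mhom}{\mu\mathrm{hom}}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\title[Fukaya categories of Hilbert schemes]{The McKay correspondence for Fukaya categories of Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D37; Secondary 14C05, 35A27.}

\begin{document}

\begin{abstract}
We prove that microlocal sheaves on the Hilbert scheme of $\kappa$ points on a holomorphic symplectic surface are equivalent to $\Sk$-equivariant microlocal sheaves on the $\kappa$-th power of the surface, for arbitrary subanalytic Legendrian supports, when $\kappa!$ is invertible.
It follows that the wrapped Fukaya category of the Hilbert scheme of a conic symplectic surface is the $\kappa$-th symmetric power of that of the surface.
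This proves Lekili's homological mirror symmetry conjecture for four infinite families of parabolic Hitchin systems.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given a smooth algebraic surface $M$, Bridgeland, King, and Reid \cite{BKR} and Haiman \cite{Hai} showed that the orbifold $[M^\kappa/\Sk]$ and its crepant resolution $\Hilb^\kappa(M)$ have the same derived category. We prove the symplectic counterpart of this theorem.

The question lies behind the Floer theory of symmetric products.
The higher-dimensional Heegaard Floer homology of Colin, Honda, and Tian \cite{CHT} is meant to model the Fukaya category of a Hilbert scheme.
It weights each branch point of a curve by $\hbar$, so at $\hbar=0$ it is the Floer theory of the orbifold.
The Hecke algebras obtained by Honda, Tian, and Yuan \cite{HTY}, and by Yuan's folded Morse flow trees \cite{Yua}, deform the group algebras of such orbifolds.
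For these theories to describe the Hilbert scheme, its Fukaya category should have an orbifold point, where it is the symmetric power of the Fukaya category of $M$.
The difficulty is that whole components of the skeleton of $\Hilb^\kappa(M)$ lie in the exceptional divisor.

Throughout the paper $\kk$ is a field in which $\kappa!$ is invertible.
Let $(M,\Omega)$ be a holomorphic symplectic surface such that $\operatorname{Re}\Omega$ has a real analytic primitive.
Write $X=\Hilb^\kappa(M)$, and let $\cV$ be the tautological bundle of rank $\kappa$ on $X$.
Then $M^\kappa\times\R$ and $X\times\R$ are contact manifolds lying over $\Sym^\kappa(M)\times\R$.
We use the holomorphic gradings, the background class $0$ on $M$, and the background class $c_1(\cV)\bmod 2$ on $X$; see Section \ref{section-review}.
For $L\subset M^\kappa\times\R$ invariant under $\Sk$, denote by $L^{[\kappa]}\subset X\times\R$ the preimage of $L/\Sk$.
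Our first result concerns the categories $\msh$ of microsheaves.

\begin{theorem}
\label{theorem-micro}
For every closed, $\Sk$-invariant, subanalytic isotropic subset $L\subset M^\kappa\times\R$, there is an equivalence
\[
\msh_{L^{[\kappa]}}(X\times\R)\simeq\msh_L(M^\kappa\times\R)^{\Sk}.
\]
It is induced by an equivalence of sheaves of categories on $\Sym^\kappa(M)\times\R$.
\end{theorem}

The surface need not be a cotangent bundle. The set $L$ need not be complex, and its singularities are arbitrary.

We call $M$ {\em conic} if it is quasi-projective and has a $\C^*$-action which scales $\Omega$ with positive weight, has compact fixed locus, and has all limits at $0\in\C$.
Then $M$ and $X$ are Liouville manifolds.
Denote their split-closed wrapped Fukaya categories by $\cW$, and write $\Sym^\kappa\mathcal{C}=\Perf(\mathcal{C}^{\otimes\kappa}\rtimes\Sk)$. The main result is:

\begin{theorem}
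\label{theorem-fukaya}
If $M$ is conic, then $\cW(\Hilb^\kappa(M))\simeq\Sym^\kappa\cW(M)$.
\end{theorem}

For $Q=\widetilde D_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$, let $M_Q$ be the minimal resolution of the quotient of the cotangent bundle of an elliptic curve by a cyclic group of order $2,3,4,6$.
By Groechenig \cite{Gro}, $\Hilb^\kappa(M_Q)$ is a moduli space of parabolic Higgs bundles.
Lekili \cite{Lek} proved that $\cW(M_Q)\simeq\Perf(\widetilde S_Q)$ for an explicit smooth surface $\widetilde S_Q$ over $\kk$, and conjectured the following \cite[Conjecture 1.12]{Lek}.

\begin{theorem}
\label{theorem-mirror}
For all four $Q$ and all $\kappa\geq1$,
\[
\cW(\Hilb^\kappa(M_Q))\simeq\Perf(\Hilb^\kappa(\widetilde S_Q)).
\]
\end{theorem}

In characteristic zero we obtain the same statement for the Kodaira fibers of types $II$, $III$, and $IV$.

\vskip.15in
We now describe the proof and the earlier work it draws on.
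In the first part of the paper we treat $M=\C^2$, using the Grothendieck--Springer sheaf as a kernel.
The closest result is the theorem of Kashiwara and Rouquier \cite{KR}, which identifies equivariant modules over a complex deformation quantization of $\Hilb^\kappa(\C^2)$ with modules over a rational Cherednik algebra.
The description by Hamiltonian reduction is that of \cite{Nak,GG}, and the relation between the Springer kernel and Haiman's isospectral Hilbert scheme was found by Ginzburg \cite{Gin}.
We correct this kernel by an explicit cube of sheaves, which plays the role of the mirabolic Harish-Chandra module of \cite{BG}.
After the correction, every morphism computation can be made where the $\kappa$ points are distinct.

We must also compare sheaves on a quotient stack with microsheaves on the stable part of its cotangent bundle.
Such comparisons are due to McGerty and Nevins \cite{MN} for $D$-modules, and to C\^ot\'e, Gammage, and Hilburn \cite{CGH} for microsheaves on hypertoric varieties.
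The two appendices prove what we need for $GL_\kappa$.
In the second part of the paper we show that the local kernels glue on any surface, and we pass to Fukaya categories by the theorem of Ganatra, Pardon, and Shende \cite{GPS}.

We only treat the orbifold point $\hbar=0$, and do not compute the deformation in $\hbar$.
The assumption on $\kk$ cannot be dropped from the local statement; see Remark \ref{remark-char}.

\section{Microsheaves on the Hilbert scheme of the plane}
\label{section-local}

\subsection{Microsheaves}

Sheaves are unbounded complexes of $\kk$-vector spaces, categories are stable $\infty$-categories, and all functors, including invariants, are derived.
We use the theory of \cite{KS} in the form explained in \cite{NS}.
For a manifold $Z$, the sheaf of categories $\msh$ on $T^*Z$ is the sheafification of
\[
O\mapsto\Sh(Z)/\{F\,|\,\ms(F)\cap O=\emptyset\}.
\]
Its sheaf of morphisms is $\mhom$, and $\msh_L$ consists of the objects supported on $L$.
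On a product $Z_1\times Z_2$ we write
\[
\cH(F,F')=\mathcal{H}om(pr_1^*F,pr_2^!F'),\qquad K\circ F=pr_{2!}(K\otimes pr_1^*F).
\]
We recall four standard properties.
\begin{enumerate}
\item[(S1)] Let $\Sigma$ be a finite set of nonzero covectors on distinct rays. The product of the stalks of $\msh$ over $\Sigma$ is the quotient of $\Sh(Z)$ by the sheaves whose microsupport misses $\Sigma$ \cite[Section 6.1]{KS}.

\item[(S2)] $\mhom$ is compatible with pullback by submersions. If $f\colon Z'\to Z$ is a proper submersion, then $\mhom(F,f_*F')$ is the direct image of $\mhom(f^*F,F')$ under $Z'\times_ZT^*Z\to T^*Z$ \cite[Section 4.4]{KS}.

\item[(S3)] If $\ms(K)\to T^*Z_2$ is proper, then $\mhom(K\circ F,F')$ is the direct image of $\mhom(K,\cH(F,F'))$ \cite[Section 7.1]{KS}.

\item[(S4)] Let $L$ be a subanalytic conic isotropic set. A microsheaf on $T^*Z\times T^*\Theta$ supported on $L\times0_\Theta$ is a local system on $\Theta$ with values in $\msh_L$. If over $O\times T^*\Theta$ it is given by a sheaf $F$ with $\ms(F)\cap(0_Z\times T^*\Theta)$ in the zero section, then over $O$ its cohomology along $\Theta$ is given by $pr_{Z*}F$ \cite[Section 6.6]{KS}, \cite{NS}.
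\end{enumerate}

\subsection{The Springer cube}

Let $V=\C^\kappa$ and $G=GL(V)$. Let $T\subset B\subset G$ be the diagonal and upper triangular subgroups, with Lie algebras $\ft\subset\fb\subset\fg$.
Put $Y=\fg\times V$.
We write points of $T^*Y$ as $(x,v,y,j)$, so that the moment map is $\mu=[x,y]+vj$.
The {\em stable locus} $U\subset T^*Y$ consists of the points where $v$ generates $V$ under $x$ and $y$.
The group $G$ acts freely and properly on $U$, and
\[
X=(\mu^{-1}(0)\cap U)/G=\Hilb^\kappa(\C^2).
\]
On $\mu^{-1}(0)$ the matrices $x,y$ are simultaneously triangularizable \cite{GG}. We therefore have maps
\[
a\colon\mu^{-1}(0)\to\Sym^\kappa(\C^2),\quad
\pi\colon X\to\Sym^\kappa(\C^2),\quad
b\colon T^*\ft\to\Sym^\kappa(\C^2),
\]
where $a$ is the joint spectrum, $\pi$ is the Hilbert--Chow map induced by $a$, and $b$ is the quotient by $\Sk$.

Fix an auxiliary manifold $E$, on which all groups act trivially.
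We keep the name of a map when we multiply it by the identity of $E$ or $T^*E$, and we put $S=\Sym^\kappa(\C^2)\times T^*E$.
An {\em equivariant sheaf} is a $G$-equivariant sheaf on $Y\times E$.
It is {\em unstable} if its microsupport misses $U\times T^*E$.
Unstable sheaves are closed under cones and direct sums.

For $0\leq r\leq\kappa$, let $\tilde Y_r$ be the variety of triples $(V_\bullet,x,v)$, where $V_\bullet$ is a complete flag preserved by $x$ and $v\in V_r$.
It is smooth of dimension $\kappa^2+r$.
The projection $\varpi\colon\tilde Y_r\to Y$ is proper, and the ordered eigenvalues give a submersion $\rho\colon\tilde Y_r\to\ft$.
For $J\subset[\kappa]=\{1,\dots,\kappa\}$ with $|J|=r$, choose $\sigma_J\in\Sk$ taking $[r]$ to $J$, and set
\[
\cK_J=(\sigma_J\rho,\varpi)_*\kk\in\Sh_G(\ft\times Y).
\]
Let $\ft^{reg}\subset\ft$ be the set of points with distinct coordinates.
Over $z\in\ft^{reg}$, the sheaf $\cK_J$ is constant on the set where $x$ has spectrum $z$ and $v\in\bigoplus_{i\in J}\ker(x-z_i)$.
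Hence over $\ft^{reg}$ the restriction maps form an $\Sk$-equivariant cube $J\mapsto\cK_J$.

\begin{lemma}
\label{lemma-cube}
This equivariant cube extends uniquely over $\ft$.
\end{lemma}
\begin{proof}
It suffices to show that for $J'\subset J$, and for any choice of $\sigma_J,\sigma_{J'}$, the group $\Hom^i(\cK_J,\cK_{J'})$ vanishes for $i<0$ and restricts isomorphically to $\ft^{reg}$ for $i=0$.
This group is the equivariant Borel--Moore homology of $\tilde Y_r\times_{\ft\times Y}\tilde Y_{r'}$ in degree $2(\kappa^2+r')-i$, where $r'=|J'|$.
Stratify the fiber product by the relative position of the two flags.
The strata can be indexed by $w\in\Sk$ so that the stratum of $w$ lies over the fixed space $\ft^w$.
It is irreducible of dimension
\[
\kappa^2-\operatorname{codim}\ft^w+\dim(V_r\cap V'_{r'}).
\]
For $w\neq1$ this is less than $\kappa^2+r'$.
The stratum of $w=1$ is the only one which meets the preimage of $\ft^{reg}$, and its dimension is $\kappa^2+r'$ because $J'\subset J$.
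\end{proof}

\begin{definition}
Let $\cK=\cK_{[\kappa]}$, and let $\cK^\flat\to\cK$ be the total fiber of the cube.
For $F\in\Sh(\ft\times E)$, define equivariant sheaves
\[
\I_JF=\cK_J\circ F=\varpi_*(\sigma_J\rho)^*F,\qquad \I F=\cK\circ F,\qquad \I^\flat F=\cK^\flat\circ F.
\]
If $F$ is $\Sk$-equivariant, put $\Phi F=(\I F)^{\Sk}$ and $\Phi^\flat F=(\I^\flat F)^{\Sk}$.
\end{definition}

Note that over $\ft^{reg}$ the sheaf $\cK^\flat$ is the extension by zero of the constant sheaf on the set where $v$ is cyclic for $x$.

\begin{lemma}
\label{lemma-ss}
We have $a(\ms(\I_JF))\subset b(\ms(F))$. If $J\neq[\kappa]$, then $\I_JF$ is unstable. In particular, the cone of $\I^\flat F\to\I F$ is unstable.
\end{lemma}
\begin{proof}
By \cite[Propositions 5.4.4 and 5.4.5]{KS}, a covector $(x,v,y,j)$ of $\ms(\I_JF)$ and some covector of $\ms(F)$ have the same pullback at a point $(V_\bullet,x,v)$.
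Vary $x$ while keeping $V_\bullet$ fixed.
We find that $y$ preserves $V_\bullet$, and that the diagonal parts of $x,y$ give the covector of $\ms(F)$ up to permutation.
If $r<\kappa$, then $V_r$ is a proper subspace which contains $v$ and is preserved by $x$ and $y$.
\end{proof}

\subsection{Morphisms}

For equivariant sheaves $P,P'$, define two sheaves on $S$ by
\begin{align*}
\cE(P,P')(O)&=\Gamma\big(a^{-1}O,\mhom(P,P')\big)^G,\\
\cE^s(P,P')(O)&=\Gamma\big(a^{-1}O\cap(U\times T^*E),\mhom(P,P')\big)^G.
\end{align*}
The global sections of the first are $\Hom(P,P')$. The second computes morphisms of microsheaves on the Hilbert scheme.

Given a cocharacter $\beta$ of $G$, let $Y^0\subset Y^+\subset Y$ be the sums of the weight spaces of weight zero and of nonnegative weight.
With $i\colon Y^+\to Y$ and $p\colon Y^+\to Y^0$, the hyperbolic localizations are
\[
h_\beta^*=p_!i^*,\qquad h^!_\beta=p_*i^!.
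\]
We use the same notation on $T^*Y$. Let $d_\beta=\dim_\R(Y^+/Y^0)$.
In Appendix \ref{section-hyperbolic} we show that $h^!_\beta\simeq h^*_{-\beta}$ and that
\begin{equation}
\label{eq-hyperbolic}
h^!_\beta\,\mhom(P,P')\simeq\mhom(h^*_\beta P[d_\beta],h^!_\beta P').
\end{equation}

\begin{lemma}
\label{lemma-stable}
For all $F$ and $P$, the restriction $\cE(\I^\flat F,P)\to\cE^s(\I^\flat F,P)=\cE^s(\I F,P)$ is an isomorphism.
In particular, $\Hom(\I^\flat F,P)=0$ if $P$ is unstable.
\end{lemma}
\begin{proof}
Fix $r<\kappa$, and let $\beta$ have weight $0$ on $\C^r\subset V$ and weight $-1$ on a complement.
Then $(T^*Y)^+$ is the set where $x$ and $y$ preserve $\C^r$ and $v\in\C^r$.

We first show that $h^*_\beta\cK^\flat=0$.
This holds over $\ft^{reg}$, since $v$ is not cyclic at any point of $Y^+$.
Given $z\in\ft$, choose a segment $\gamma\colon[0,1)\to\ft$ starting at $z$ and otherwise contained in $\ft^{reg}$.
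The pullback of each $\tilde Y_{|J|}$ along $\gamma$ is a manifold with boundary, proper over $[0,1)\times Y$.
Hence each $\gamma^*\cK_J$, and so $\gamma^*\cK^\flat$, is the $*$-extension of its restriction to $(0,1)$.
By Lemma \ref{lemma-braden}, $h^*_\beta$ commutes with this extension. Therefore $h^*_\beta\cK^\flat$ vanishes over $z$.

By base change, $h^*_\beta\I^\flat F=0$.
By (\ref{eq-hyperbolic}), the sheaf $\mathcal{M}=\mhom(\I^\flat F,P)$ then satisfies $p_*i^!\mathcal{M}=0$.

Let $U_r\subset T^*Y$ be the set where $v$ generates a subspace of dimension $r$.
These sets stratify $T^*Y\backslash U$.
The stratum $U_r$ fibers $G$-equivariantly over a Grassmannian.
Its fiber $A$ over $\C^r$ is the preimage in $(T^*Y)^+$ of an open subset of $T^*Y^0$.
Since $a$ is continuous and invariant, we have $a=a\circ p$ on $(T^*Y)^+\cap\mu^{-1}(0)$.
Hence $i^!\mathcal{M}$ has no cohomology on $(A\times T^*E)\cap a^{-1}O$ for any open $O\subset S$.
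By equivariance, $\mathcal{M}$ has no local cohomology along $U_r$ over $O$. This holds for all $r<\kappa$, which proves the lemma.
\end{proof}

Let $S^\circ\subset S$ be the set where the covector of $T^*E$ is nonzero.
By (S1) and Lemma \ref{lemma-ss}, over $S^\circ$ the functor $\I$ induces a morphism from $b_*\msh$ to the direct image of the sheaf of equivariant microsheaves.
Lemma \ref{lemma-cube} gives isomorphisms $\I F\simeq\I(w^*F)$ for $w\in\Sk$.

\begin{proposition}
\label{prop-ff}
The functor $\Phi^\flat$ is fully faithful. Over $S^\circ$, the natural map
\[
\bigoplus_{w\in\Sk}b_*\mhom(w^*F,F')\to\cE^s(\I F,\I F')
\]
is an isomorphism for all $F,F'\in\Sh(\ft\times E)$.
\end{proposition}
\begin{proof}
Let $\beta$ have weights $\kappa,\dots,2,1$ on $V$. Then $Y^+=\fb\times V$ and $Y^0=\ft$.
The sheaf $\I F'$ is obtained from the $B$-equivariant sheaf $i_*p^*F'$ by direct image along $G/B$.
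Hence $\I$ has the left adjoint $\mathrm{R}P=(h^*_\beta P[d_\beta])_T$, where the subscript denotes coinvariants.

\vskip.1in
\noindent(1) We compute $\mathrm{R}\I^\flat$.
Let $\mathcal{R}=h^*_\beta\cK^\flat[d_\beta]$, a constructible sheaf of $C_*(T)$-modules on $\ft\times\ft$.
Decompose $\varpi^{-1}(Y^+)\subset\tilde Y_r$ by Schubert cells. Each piece is a bundle of affine spaces over the graph $\Gamma_w\subset\ft\times\ft$ of a permutation.
Thus $\mathcal{R}$ is a finite extension of shifts of the sheaves $\kk_{\Gamma_w}$.
Its direct image under the finite map $\bigcup_w\Gamma_w\to\ft$ is therefore locally constant.

Over a regular point of $\Gamma_w$, the pairs $(x,v)\in Y^+$ with $v$ cyclic form a free $B$-orbit.
The stalk of $\mathcal{R}$ there is the free module $C_*(T)$.
By local constancy, every stalk of $\mathcal{R}$ is a perfect $C_*(T)$-module.
Next, the maps $\cK^\flat\to\cK\simeq w^*\cK$ give by adjunction a map $\mathcal{R}_T\to\bigoplus_w\kk_{\Gamma_w}$.
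It is an isomorphism over $\ft^{reg}$, and so everywhere, again by local constancy. Hence
\begin{equation}
\label{eq-monad}
\mathrm{R}\I^\flat F\simeq\bigoplus_w w^*F,
\end{equation}
and the components of the unit are the maps $\I^\flat F\to\I F\simeq\I(w^*F)$.
By Lemmas \ref{lemma-ss} and \ref{lemma-stable},
\[
\Hom(\I^\flat F,\I^\flat F')=\Hom(\I^\flat F,\I F')=\bigoplus_w\Hom(w^*F,F').
\]
This says that $\Phi^\flat$ is fully faithful on objects of the form $\bigoplus_ww^*F$.
Since $\kappa!$ is invertible, every $\Sk$-equivariant sheaf is a summand of such an object.

\vskip.1in
\noindent(2) We microlocalize the adjunction. Put $P=\I^\flat F$. By (S2),
\[
\cE(P,\I F')(O)=\Gamma\big(a^{-1}O,\mhom(P,i_*p^*F')\big)^B.
\]
The sheaf on the right is supported on $(T^*Y)^+\times T^*E$, so its direct image under $p$ is its hyperbolic localization $h^!_\beta$.
Since $h^!_\beta i_*p^*F'=F'$, formula (\ref{eq-hyperbolic}) gives
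\[
\cE(P,\I F')\simeq b_*\mhom(\mathcal{R}\circ F,F')^T\simeq b_*\mhom(\mathrm{R}P,F').
\]
The last step holds because $\mathcal{R}$ has perfect stalks, and so lies in the thick subcategory generated by sheaves of the form $C_*(T)\otimes\mathcal{R}'$.

Denote the inverse of this isomorphism by $\theta$. It is natural in $F'$.
On global sections it shows that $u=\theta(\mathrm{id})\colon P\to\I\mathrm{R}P$ is a universal arrow.
Hence $u$ is the unit, up to an automorphism of $\mathrm{R}P$.
By (S1), a germ $g$ of $b_*\mhom(\mathrm{R}P,F')$ at a point of $S^\circ$ is a fraction of morphisms of sheaves.
Naturality then gives $\theta(g)=\I(g)\circ u$.
The result follows from (\ref{eq-monad}) and Lemma \ref{lemma-stable}.
\end{proof}

\subsection{Objects}

We use the following result of Achar and Henderson \cite[Propositions 2.3 and 3.3]{AH}.
Let $\mathcal{N}\subset\fg$ be the nilpotent cone.
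The group $G$ has finitely many orbits on $\mathcal{N}\times V$. Each orbit closure has a resolution of the form
\begin{equation}
\label{eq-resolution}
\psi\colon\{(W_\bullet,x,v)\,|\,xW_l\subset W_{l-1}\text{ for all }l,\ v\in W_{l_0}\}\to\mathcal{N}\times V,
\end{equation}
where $W_\bullet$ ranges over the partial flags of a fixed type and $l_0$ is fixed.

\begin{proposition}
\label{prop-generation}
Every equivariant sheaf $P$ receives a map $\Phi^\flat F\to P$ with unstable cone.
\end{proposition}
\begin{proof}
The functor $\Phi^\flat$ is fully faithful and preserves sums, and its image has no maps to unstable sheaves.
Hence the sheaves $P$ with the stated property are closed under shifts, cones, and sums.
By Lemma \ref{lemma-ss} they include all $\I_JF$.
It remains to show that $P=0$ if $\Hom(\I_JF,P)=0$ for all $J$ and $F$.

Let $\beta_r$ have strictly decreasing nonzero weights, exactly $r$ of them positive.
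Up to shift, the right adjoint of $\I_{[r]}$ is $(h^!_{\beta_r})^T$.
Taking $T$-invariants is conservative, because $C_*(T)$ is a finite extension of trivial modules.
So the assumption on $P$ says that $h^*_{-\beta_r}P=h^!_{\beta_r}P=0$ for all $r$.
By base change, this condition passes to the restriction of $P$ to a fiber of $Y\times E\to\ft/\Sk\times E$.
It is therefore enough to show that the sheaves $\I_J\kk_z$ generate the equivariant sheaves on the fiber under $z\in\ft$.

Decomposing $V$ into generalized eigenspaces writes this fiber, modulo $G$, as a product of stacks of the form $(\mathcal{N}\times V)/G$.
The sheaves $\I_J\kk_z$ are the corresponding external products. The argument below applies factor by factor, so we take $z=0$.

Consider (\ref{eq-resolution}) and let $r=\dim W_{l_0}$.
The sheaves $\I_{[r]}\kk_0$ and $\psi_*\kk$ are obtained by the same induction from the Levi subgroup of $W_\bullet$.
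The first is induced from its Springer sheaf, and the second from the skyscraper sheaf at $0$.
A shift of the skyscraper is a summand of the Springer sheaf: the natural maps in the two directions compose, up to sign, to the Euler characteristic of the flag variety of the Levi subgroup, which divides $\kappa!$.
Hence a shift of $\psi_*\kk$ is a summand of $\I_{[r]}\kk_0$.

The sheaf $\psi_*\kk$ is supported on an orbit closure and is constant of rank one on the orbit.
The stabilizer of $(x,v)$ is connected, being Zariski open in an affine space.
Thus the constant sheaf generates the equivariant sheaves on the orbit.
Induction on the dimension of the orbit completes the proof.
\end{proof}

\subsection{The plane}

Now take $E=\R_t$ and restrict to the covectors $\tau dt$ with $\tau>0$.
We identify conic subsets of this region with subsets of the contactizations $T^*\ft\times\R$, $T^*Y\times\R$, and $X\times\R$.
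In this subsection, a microsheaf on $X\times\R$ means a $G$-equivariant microsheaf on $U\times\R$.

\begin{theorem}
\label{theorem-plane}
Let $L$ be a closed, invariant, subanalytic isotropic subset of $T^*\ft\times\R$, defined over an open subset of $\Sym^\kappa(\C^2)\times\R$.
Over this open set, $\Phi$ induces an equivalence
\[
(b_*\msh_L)^{\Sk}\simeq\pi_*\msh_{L^{[\kappa]}}.
\]
\end{theorem}
\begin{proof}
First impose no support condition.
By Proposition \ref{prop-ff}, the morphism $\Phi\colon(b_*\msh)^{\Sk}\to\pi_*\msh$ is fully faithful on the objects $\bigoplus_ww^*F$, and hence on all objects.
In particular, $F$ vanishes near $b^{-1}(s)$ if and only if $\Phi F$ vanishes near $\pi^{-1}(s)$.
So $F$ is supported on $L$ if and only if $\Phi F$ is supported on $L^{[\kappa]}$.

It remains to show that a microsheaf $\cG$ on $L^{[\kappa]}$, defined near $\pi^{-1}(s)$, lies in the image of the stalk of $\Phi$ at $s$.
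This image is a thick subcategory, since the source is idempotent complete.
By Proposition \ref{prop-generation}, it contains the microlocalization of every equivariant sheaf.
Let $q\colon\mu^{-1}(0)\cap U\to X$ be the frame bundle of $\cV$.
By Proposition \ref{prop-extension}, the image contains $\cG\otimes q_*\kk$.

Since $H^*(BG)=\kk[c_1,\dots,c_\kappa]$, the local system $q_*\kk$ is the tensor product of the cones of the maps $c_l(\cV)\colon\kk[-2l]\to\kk$.
These maps are nilpotent, and the cone of a power of a map is an iterated extension of shifts of the cone of the map.
Hence $\cG$ lies in the thick subcategory generated by $\cG\otimes q_*\kk$.
\end{proof}

\begin{remark}
\label{remark-char}
Theorem \ref{theorem-plane} fails for $\kappa=2$ in characteristic $2$.
Let $L$ be the zero section, so that no nonzero object on the left is supported on the diagonal.
The part of $L^{[2]}$ over the diagonal is a smooth Legendrian $\C\times\mathbb{P}^1$.
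It carries a microsheaf of rank one, since there is no sign obstruction.
\end{remark}

\section{Equivalence to the symmetric product}

\subsection{Review of microsheaves on contact manifolds}
\label{section-review}

A cooriented contact manifold with a Maslov datum carries a sheaf of categories $\msh$, which we also view on the symplectization \cite{NS}.
A stable polarization determines a Maslov datum, and the fiber polarization of a cosphere bundle gives the sheaf of Section \ref{section-local}.
The construction is natural for contactomorphisms which preserve the datum.
The operations $\boxtimes$ and $\cH$, and the identity kernel on the diagonal, are defined in this generality; see also \cite{KL2,LNS}.

Suppose the contact distribution is a complex symplectic bundle.
Its structure group reduces to a compact symplectic group, which is $2$-connected, so there is a canonical Maslov datum \cite{CKNS}.
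For a complex line bundle $\mathcal{L}$, let $\eta(\mathcal{L})$ be the twist of this datum by the gerbe of square roots of $\mathcal{L}$.
A complex stable polarization $\mathcal{P}$ induces $\eta(\det\mathcal{P})$.
In Floer theory, $\eta(\mathcal{L})$ corresponds to the holomorphic grading and the background class $c_1(\mathcal{L})\bmod2$ \cite[Section 5.3]{GPS}.

Let $M$ be as in the introduction, with $\operatorname{Re}\Omega=d\lambda$.
A {\em chart} is an injective holomorphic symplectic map $\varphi=(x,y)\colon M'\to\C^2$ on an open set $M'\subset M$, possibly disconnected, together with a function $f$ such that $\lambda=\operatorname{Re}(y\,dx)+df$.
Every finite subset of $M$ lies in a chart.
Using the coordinate $t+\sum_lf(p_l)$ over the cycle $\sum_lp_l$, a chart gives open embeddings
\[
(M')^\kappa\times\R\to T^*\ft\times\R,\qquad\Hilb^\kappa(M')\times\R\to\Hilb^\kappa(\C^2)\times\R.
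\]
The functions $f$ of two charts differ locally by the real part of a holomorphic function, and the sum of a holomorphic function over a subscheme is holomorphic on $X$.
Hence these embeddings define a real analytic contact structure on $X\times\R$.
On a family of commuting triangular matrices we have $\operatorname{tr}(y\,dx)=\sum_ly_l\,dx_l$, so $L^{[\kappa]}$ is isotropic.

We give $X\times\R$ the Maslov datum $\eta(\det\cV)$.
We give $M^\kappa\times\R$ the $\Sk$-equivariant datum $\eta(\det\C^\kappa)$, where $\C^\kappa$ is the permutation representation.
The two agree where the $\kappa$ points are distinct.

In a chart these data give the categories of Theorem \ref{theorem-plane}.
This is clear for $T^*\ft$.
For $X$, take a highly connected Stiefel variety $\mathrm{St}$ with a free $G$-action.
A section of $(\mu^{-1}(0)\cap U)\times_G\mathrm{St}\to X$ embeds $X$ into $T^*(Y\times_G\mathrm{St})$, and the fibers polarize the normal bundle.
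For this embedding, the definition in \cite{NS} yields the equivariant microsheaves on $U$.
The resulting stable polarization is the tangent complex of $Y/G$, whose determinant is $\det\cV$.
See also \cite{CGH,BBMY}.

\subsection{The kernel}

Let $\mathbb{M}$ and $\mathbb{X}$ be the symplectizations of $M^\kappa\times\R$ and $X\times\R$.
Let $\mathbb{I}\subset\overline{\mathbb{M}}\times\mathbb{X}$ be their fiber product over $\Sym^\kappa(M)\times\{(t,\tau)\,|\,\tau>0\}$.
It is the isospectral Hilbert scheme times a half-plane.
Away from the big diagonal $\Delta\subset M^\kappa$, it is the graph of a local isomorphism which matches the Maslov data.
There it carries the identity kernel $\cK_0$, which is $\Sk$-equivariant.

Given a chart $\varphi$, the sheaf $\cK\boxtimes\kk_{\{t_1=t_2\}}$ defines a microsheaf $\cK_\varphi$ over $(M')^\kappa$. It is supported on $\mathbb{I}$ by Lemma \ref{lemma-ss}.
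It has rank one over $\ft^{reg}$, and hence everywhere off $\Delta$.
We normalize its shift so that off $\Delta$ it is locally isomorphic to $\cK_0$.
Another identification of the Maslov data changes $\cK_\varphi$ by a local system of rank one.
This local system is trivial locally on $M^\kappa$, since the fibers of $\pi$ are simply connected.

\begin{proposition}
\label{prop-kernel}
$\cK_0$ extends to an $\Sk$-equivariant microsheaf $\cK_M$ on $\mathbb{I}$ which, locally on $M^\kappa$, is isomorphic to $\cK_\varphi$ for every chart $\varphi$.
\end{proposition}
\begin{proof}
For $O\subset M^\kappa$ open, let $\mathfrak{K}(O)$ be the groupoid of microsheaves on $\mathbb{I}|_O$ which, locally on $O$, are isomorphic to some $\cK_\varphi$.
We claim that $\mathfrak{K}$ is a $\kk^\times$-gerbe.

The germs of charts at a finite subset of $M$ form a path-connected space.
Indeed, rescaling deforms a change of charts to its linear parts, and both $SL_2(\C)$ and the configuration spaces of $\C^2$ are connected.
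A path of charts induces contact isotopies of the two factors which together preserve $\mathbb{I}$.
The homogeneous Hamiltonian of the product isotopy then vanishes on $\mathbb{I}$.
Hence the kernels $\cK_\varphi$ along the path form a microsheaf on $\mathbb{I}\times0_{[0,1]}$, and they are isomorphic by (S4).

Next apply Proposition \ref{prop-ff} with $E=\ft\times\R^2$ and with $F=F'$ the constant sheaf on the diagonal of $(\ft\times\R)^2$.
Then $\I F$ is the kernel defining $\cK_\varphi$.
The sheaf $\mhom(w^*F,F)$ is constant of rank one on its support, and lies in degree $\operatorname{codim}_\R\ft^w$.
So the direct image of $\mhom(\cK_\varphi,\cK_\varphi)$ to $M^\kappa$ is zero in negative degrees and is $\kk$ in degree zero.
This proves the claim.

Since $\Delta$ has real codimension $4$, the local cohomology of $\kk^\times$ along $\Delta$ vanishes in degrees at most $3$.
Thus $\mathfrak{K}(M^\kappa)\to\mathfrak{K}(M^\kappa\backslash\Delta)$ is an equivalence of groupoids.
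It commutes with $\Sk$, so $\cK_0$ extends together with its equivariant structure.
\end{proof}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{theorem-micro}]
Consider the sheaves of categories $\mathcal{A}=(b_*\msh_L)^{\Sk}$ and $\mathcal{B}=\pi_*\msh_{L^{[\kappa]}}$ on $\Sym^\kappa(M)\times\R$.
For local sections $F$ of $\mathcal{A}$ and $\cG$ of $\mathcal{B}$, define a sheaf
\[
\mathbf{B}(F,\cG)(O)=\Gamma\big(\mathbb{I}|_O,\mhom(\cK_M,\cH(F,\cG))\big)^{\Sk}.
\]
We call a section $c$ of $\mathbf{B}(F,\cG)$ {\em universal at $s$} if it induces an isomorphism $\Hom(\cG,-)\to\mathbf{B}(F,-)_s$ of functors on the stalk $\mathcal{B}_s$.
The triples $(F,\cG,c)$ with $c$ universal at every point form a sheaf of categories $\mathcal{T}$.
We show that both projections $\mathcal{A}\leftarrow\mathcal{T}\to\mathcal{B}$ are equivalences.
The base has finite dimension, so this can be checked on stalks.

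Near $s$, choose a chart $\varphi$ and an isomorphism $\cK_M\simeq\cK_\varphi$ near the corresponding orbit in $M^\kappa$.
The two equivariant structures differ by a character of the stabilizer.
Twisting by this character is an autoequivalence of $\mathcal{A}$ near $s$, so we may assume that they agree.
The microsupport of $\cK\boxtimes\kk_{\{t_1=t_2\}}$ is finite over $T^*(Y\times\R)$ by Lemma \ref{lemma-ss}.
Hence (S3) and Theorem \ref{theorem-plane} give isomorphisms of sheaves near $s$,
\[
\mathbf{B}(F,\Phi F')\simeq\cE^s(\Phi F,\Phi F')\simeq\mathcal{H}om_{\mathcal{A}}(F,F').
\]
They are natural for morphisms of sheaves, and so by (S1) for morphisms in each stalk.
By Theorem \ref{theorem-plane}, $\Phi$ is an equivalence near $s$.
A germ of a triple is therefore the same as a morphism $F\to F'$ in $\mathcal{A}_s$.
It is universal at $s$ exactly when this morphism is invertible, and then it is universal at all nearby points.
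So $\mathcal{T}_s$ is the category of isomorphisms in $\mathcal{A}_s$, and both projections are equivalences.
\end{proof}

\subsection{Fukaya categories}

From now on $M$ is conic.
A multiple of the generator of $\R_{>0}\subset\C^*$ is a Liouville vector field for $\operatorname{Re}\Omega$.
Its core $\Lambda$, the set of points which have a limit at $\infty$, is a compact isotropic subvariety.
The Liouville field is gradient-like for the moment map of $S^1$ in an equivariant projective embedding.
This function is Morse--Bott, so $M$ is Weinstein up to deformation.
Since $\pi$ is proper, the same statements hold for $X$, whose core is $\pi^{-1}(\Sym^\kappa\Lambda)$.

By \cite[Theorem 1.4]{GPS}, a real analytic Liouville manifold $Z$ which is Weinstein up to deformation, is stably polarized, and has subanalytic isotropic core $\mathfrak{c}$ satisfies
\begin{equation}
\label{eq-gps}
\cW(Z)^{op}\simeq\msh_{\mathfrak{c}}(\mathfrak{c})^c,
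\end{equation}
where the superscript denotes compact objects.
To apply this to $X$, we need a polarization with the right background class.

\begin{lemma}
\label{lemma-polarization}
$X$ has a stable polarization which induces $\eta(\det\cV)$.
\end{lemma}
\begin{proof}
Let $\mathcal{Z}\subset X\times M$ be the universal subscheme, and let $\chi$ be the Euler pairing along $M$.
By \cite[Proposition 2.2]{EGL} and Serre duality,
\[
[TX]=\cV+\cV^\vee-\chi(\mathcal{O}_{\mathcal{Z}},\mathcal{O}_{\mathcal{Z}})
\]
in topological $K$-theory.
Since $M$ retracts onto $\Lambda$, the group $K^*_c(M)$ is free.
It has a basis consisting of the point class, lifts $e_l$ of a basis $C_l$ of $H_2(M)$, and lifts of a basis of $H_1(M)$.
We have $\chi(e_l,e_m)=-C_l\cdot C_m$, and all other pairings vanish for degree reasons.

Let $u_l\in K^0(X)$ be the coefficient of $e_l$ in the K\"unneth decomposition of $[\mathcal{O}_{\mathcal{Z}}]$.
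It has rank zero, since the fibers of $\mathcal{Z}\to X$ are finite. Then
\[
\chi(\mathcal{O}_{\mathcal{Z}},\mathcal{O}_{\mathcal{Z}})=-\sum_{l,m}(C_l\cdot C_m)\,u_l^\vee u_m.
\]
The intersection form is symmetric and even, so this class equals $A+A^\vee$ for an integer combination $A$ of the products $u_l^\vee u_m$.
In particular, $c_1(A)=0$.
Hence $[TX]=\mathcal{P}+\mathcal{P}^\vee$, where $\mathcal{P}=\cV-A$ has $c_1(\mathcal{P})=c_1(\cV)$.

The bundle $TX$ is quaternionic.
With a complex structure compatible with the real symplectic form, it is therefore isomorphic to the holomorphic tangent bundle, and so stably isomorphic to $\mathcal{P}_\R\otimes\C$.
This is an oriented stable polarization with $w_2=c_1(\cV)\bmod 2$.
After changing the isomorphism by a map $X\to U(1)$, its grading is the holomorphic one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-fukaya}]
Since $H^4(M)=0$, the $SL_2(\C)$-bundle $TM$ is topologically trivial.
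We polarize $M$ by a trivial complex line subbundle.
The product polarization of $M^\kappa$ is the permutation representation, so it induces our equivariant Maslov datum.
Take $L=\Lambda^\kappa\times\{0\}$.
By the K\"unneth formula for microsheaves on compact isotropic sets \cite{KL2}, the external product is an equivalence
\[
\msh_\Lambda(\Lambda)^{\otimes\kappa}\simeq\msh_L(L),
\]
and it commutes with permutations.
By (\ref{eq-gps}) for $M$, the compact objects in the $\Sk$-invariants of the left side form $\Sym^\kappa\cW(M)^{op}$.
By Theorem \ref{theorem-micro}, Lemma \ref{lemma-polarization}, and (\ref{eq-gps}) for $X$, those of the right side form $\cW(X)^{op}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-mirror}]
Cotangent scaling makes $M_Q$ conic.
The Liouville form and the background class on $\Hilb^\kappa(M_Q)$ are then those of \cite[Conjecture 1.12]{Lek}.
Let $\Pi_Q$ be the multiplicative preprojective algebra of $Q$ with all parameters equal to $1$.
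Lekili proves that $\cW(M_Q)\simeq\Perf\Pi_Q$ \cite[Theorem 1.1]{Lek}, and that
\[
\Perf(\Pi_Q^{\otimes\kappa}\rtimes\Sk)\simeq\Perf(\Hilb^\kappa(\widetilde S_Q))
\]
when $\kappa!$ is invertible \cite[Section 6]{Lek}.
Now apply Theorem \ref{theorem-fukaya}.
\end{proof}

\begin{remark}
The relatively minimal elliptic surfaces over $\C_c$ given by $y^2=x^3+c$, $y^2=x^3+cx$, and $y^2=x^3+c^2$ are conic for $\Omega=dc\wedge dx/y$.
Their cores are the Kodaira fibers of types $II$, $III$, and $IV$.
For each of them, \cite[Corollary 1.4]{Lek} gives a smooth surface $\widetilde S$ with $\cW(M)\simeq\Perf(\widetilde S)$.
The Liouville form used there is linearly homotopic to ours on $\{|c|\leq\epsilon\}$.
For $\kk=\C$, Theorem \ref{theorem-fukaya} and \cite{BKR,Hai} give $\cW(\Hilb^\kappa(M))\simeq\Perf(\Hilb^\kappa(\widetilde S))$.
The same holds over any field of characteristic zero, since the McKay kernel is defined over the ground field.
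\end{remark}

\appendix

\section{Hyperbolic localization}
\label{section-hyperbolic}

Let $\R_{>0}$ act on complex vector spaces $Y^>$ and $Y^<$ with positive and negative weights, and trivially on a locally compact space $Z$.
We consider $\R_{>0}$-equivariant sheaves on $\mathcal{Y}=Z\times Y^>\times Y^<$.
Put $\mathcal{Y}^+=Z\times Y^>$ and $\mathcal{Y}^-=Z\times Y^<$.
Let $h^*_\pm=p_{\pm!}i_\pm^*$ and $h^!_\pm=p_{\pm*}i_\pm^!$, where $i_\pm\colon\mathcal{Y}^\pm\to\mathcal{Y}$ and $p_\pm\colon\mathcal{Y}^\pm\to Z$.
The first lemma is Braden's theorem \cite{Bra}. We include a proof because our sheaves need not be constructible.

\begin{lemma}
\label{lemma-braden}
$h^!_\pm\simeq h^*_\mp$. Consequently these functors commute with $*$-pullback and $*$-pushforward in $Z$.
\end{lemma}
\begin{proof}
Let $e$ denote the zero sections.
For a contracting action we have $p_*=e^*$ and $p_!=e^!$ \cite[Proposition 3.7.5]{KS}.
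The two functors $h^!_+$ and $h^*_-$ thus agree on sheaves supported on $\mathcal{Y}^+$.
It remains to show that $h^*_-P=0$ when $P$ is a $*$-extension from $\mathcal{Y}\backslash\mathcal{Y}^+$.

The stalk of $P$ at $z\in Z$ is the colimit of its sections over the boxes $O\times D^>\times(D^<\backslash0)$, where $O$ is a neighborhood of $z$ and $D^>,D^<$ are small balls.
Each orbit which meets a box does so in an interval.
Let $\Sigma\subset Y^<$ be the unit sphere.
Flowing to the slice $Z\times Y^>\times\Sigma$ identifies these sections with the sections over a cofinal system of neighborhoods of $\{z\}\times\{0\}\times\Sigma$.
Hence $P_z$ is the cohomology of $P$ on this sphere, which says that $(e^!i_-^*P)_z=0$.
The last assertion holds because $h^*$ commutes with pullback and $h^!$ commutes with pushforward.
\end{proof}

\begin{proposition}
Suppose $Z$ is a manifold, and give $T^*\mathcal{Y}$ the lifted action. There is a natural isomorphism on $T^*Z$,
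\[
h^!_+\mhom(P,P')\simeq\mhom(h^*_+P,h^!_+P')[-\dim_\R Y^>].
\]
\end{proposition}
\begin{proof}
By definition, $\mhom(P,P')$ is obtained from $\cH(P,P')$ by specialization along the diagonal, followed by the Fourier--Sato transform \cite[Definition 4.4.1]{KS}.
We move $h^!_+$ through these three operations.

First, the identities
\[
(f\times g)^!\cH(P,P')=\cH(f^*P,g^!P'),\qquad(f\times g)_*\cH(P,P')=\cH(f_!P,g_*P')
\]
give $h^!_+\cH(P,P')=\cH(h^*_+P,h^!_+P')$ for the diagonal action.

Second, put $Y'=Y^>\times Y^<$.
The deformation to the normal cone of the diagonal of $\mathcal{Y}$ is $\tilde Z\times Y'\times Y'$, where $\tilde Z$ is the corresponding space for $Z$.
Where the deformation parameter $u$ is positive, its map to $\mathcal{Y}\times\mathcal{Y}$ is given on the fibers by the equivariant isomorphism $(y_1,y_2)\mapsto(y_1,y_1+uy_2)$.
Specialization is thus a composite of $*$-pullbacks and a $*$-pushforward in the base.
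It commutes with $h^!_+$ by Lemma \ref{lemma-braden}.

Third, the Fourier--Sato transform commutes with $i^!$ and $p_*$ in the base of a vector bundle \cite[Proposition 3.7.13]{KS}.
On the fiber $Y'$, the functor $h^!_+$ is $!$-restriction to $0\in Y^<$ and $*$-pushforward along $Y^>$.
By \cite[Proposition 3.7.14]{KS}, these become $*$-pushforward along $(Y^<)^*$ and $!$-restriction to $0\in(Y^>)^*$ shifted by $\dim_\R Y^>$.
Dualizing reverses the weights, so this is $h^!_+[\dim_\R Y^>]$ on $(Y')^*$.
\end{proof}

\section{Extension}

We keep the notation of Theorem \ref{theorem-plane}.
Write $N=\mu^{-1}(0)\cap U$, and let $\tilde L\subset N\times\R$ be the preimage of $L^{[\kappa]}$.

\begin{proposition}
\label{prop-extension}
Let $\cG$ be a microsheaf on $L^{[\kappa]}$ defined near $\pi^{-1}(s)$.
There is an equivariant sheaf on $Y\times\R$ whose microlocalization near $\pi^{-1}(s)$ contains $\cG\otimes q_*\kk$ as a summand.
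\end{proposition}

We start from the doubling theorem, which is due to Guillermou \cite{Gui} for smooth Legendrians.
The general case is in \cite[Section 7]{NS} and \cite[Theorem 4.47]{KL1}; see also \cite[Theorem 5.2.1]{LNS}.
We only use the following consequence.

\begin{theorem}
\label{theorem-double}
Let $\tilde L\subset T^*Y\times\R$ be a locally closed subanalytic isotropic set, $\cG$ a microsheaf on $\tilde L$, and $C\subset\tilde L$ a compact subset.
There are an arbitrarily small compact neighborhood $L_0\subset\tilde L$ of $C$, an open set $O\supset C$, and sheaves $P_\epsilon$ on $Y\times\R$ for small $\epsilon>0$, such that:
\begin{enumerate}
\item the microsupport at infinity of $P_\epsilon$ lies in any given neighborhood of $L_0$ once $\epsilon$ is small;
\item inside $O$, it lies in the disjoint union of $\tilde L$ and the translate of $\tilde L$ by $\epsilon$ in $t$;
\item the microlocalization of $P_\epsilon$ along $\tilde L\cap O$ is $\cG$.
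\end{enumerate}
\end{theorem}

These sheaves are not equivariant.
We average them over the maximal compact subgroup $G_c=U(\kappa)$, and stretch them to infinity in the remaining directions.

\begin{proof}[Proof of Proposition \ref{prop-extension}]
(1) We choose coordinates near $N$.
Let $\fh$ be the space of Hermitian matrices, and identify $\fg^*$ with $\fg$ by $\operatorname{Re}\operatorname{tr}$.
Choose a $G_c$-reduction $N_c\subset N$ with a connection $\theta_c$.
Then $(w,\xi)\mapsto e^\xi w$ identifies $N_c\times\fh$ with $N$, and the induced $G$-connection is
\[
\theta=(de^\xi)e^{-\xi}+\Ad(e^\xi)\theta_c.
\]
Work over a relatively compact neighborhood of the fiber in $X$.
The equivariant coisotropic neighborhood theorem identifies a $G$-invariant neighborhood of $N$ in $U$ with
\begin{equation}
\label{eq-model}
\{(e^\xi w,m)\in N\times\fg\ |\ |\Ad(e^{-\xi})m|<\delta\},
\end{equation}
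where $\mu=m$ and the symplectic form has the primitive $q^*\lambda_X+\langle m,\theta\rangle$.
This primitive agrees with the canonical one along $N$.
So the identification lifts to an equivariant contactomorphism after multiplying by $\R$, which is the identity on $N\times\R$.

Write $\langle m,\theta\rangle=\langle\nu,\theta_c\rangle+\langle\zeta,d\xi\rangle$.
This identifies $N\times\fg$ with $\hat X\times T^*\fh$, where $\hat X$ has coordinates $(w,\nu)$ and $T^*\fh$ has coordinates $(\xi,\zeta)$.
The set $\tilde L$ is the product of a subset of $\hat X\times\R$ with the zero section of $T^*\fh$.
The moment map of $G_c$ vanishes exactly when $m$ is Hermitian, and then
\[
\zeta=\frac{\sinh(\ad\xi)}{\ad\xi}\,m,\qquad\Ad(e^{-\xi})m=\frac{2\ad\xi}{e^{2\ad\xi}-1}\,\zeta.
\]
The operator $\ad\xi$ is self-adjoint of norm at most $2|\xi|$. Hence for Hermitian $m$,
\begin{equation}
\label{eq-estimate}
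|m|\leq|\zeta|,\qquad|\Ad(e^{-\xi})m|\leq(1+4|\xi|)|\zeta|.
\end{equation}

\vskip.1in
\noindent(2) Let $C\subset N_c\times\R$ be the preimage of $s$.
Apply Theorem \ref{theorem-double} to $\cG$, forgetting its equivariant structure, with $L_0\subset\{|\xi|<1\}$.
We may take $O=O_0\times\{|\xi|<c,|\zeta|<c\}$, where $O_0\subset\hat X\times\R$ is $G_c$-invariant.
Fix $\epsilon$ so small that $|\xi|<1$ and $|\zeta|<\min(c,\delta/5)$ on the microsupport of $P_\epsilon$.
Shrink $O_0$ so that $O$ misses the translate of $\tilde L$.
Then inside
\[
O'=O_0\times\{|\xi|<c\},
\]
with no condition on $\zeta$, the microsupport of $P_\epsilon$ lies in $\tilde L$.

Let $P^1$ be the direct image along $G_c$ of the family of translates $g^*P_\epsilon$, and let $D$ be its microsupport at infinity.
The compact set $D$ satisfies the same bounds, $m$ is Hermitian on $D$, and $D\cap O'\subset\tilde L$.
By (S4), the microlocalization of $P^1$ on $O'$ is $C^*(G_c)\otimes\cG$.

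\vskip.1in
\noindent(3) For $r\geq1$, let $D^r$ be the image of $D$ under $(\xi,\zeta)\mapsto(r\xi,\zeta/r)$.
This dilation preserves the contact form and commutes with $G_c$, so $m$ stays Hermitian.
By (\ref{eq-estimate}), $D^r$ stays in the region (\ref{eq-model}), and
\[
|\mu|\leq\delta/r\ \text{ on }D^r,\qquad D^r\cap O'\subset\tilde L.
\]
Cut off the Hamiltonian of the dilation outside a neighborhood of the moving compact set $D^r$.
By \cite{GKS}, there is a sheaf $\mathbf{P}$ on $Y\times\R\times[1,\infty)$ which extends $P^1$ and whose slice at $r$ has microsupport $D^r$ at infinity. Define
\[
P^\infty=\varinjlim_R\,pr_*(\mathbf{P}|_{r>R}).
\]
By the microsupport estimate for nearby cycles \cite{KS,NS}, every point of $\ms(P^\infty)$ is a limit of points in the microsupports of the slices, as $r\to\infty$.
Such a point lies in the zero section or is $\tau$ times a point of $D^r$, and $\tau$ is bounded along a convergent sequence.
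Hence $\mu=0$ on $\ms(P^\infty)$.

The Hamiltonian of the dilation is a multiple of $\langle\zeta,\xi\rangle$, which vanishes on $\tilde L$.
So (S4) applies to $\mathbf{P}$ over $O'$.
It shows that the maps in the colimit are isomorphisms on $O'$, and that the microlocalization of $P^\infty$ there is again $C^*(G_c)\otimes\cG$.

\vskip.1in
\noindent(4) Since $\mu=0$ on $\ms(P^\infty)$, the family $g^*P^\infty$ is locally constant in $g\in G$ \cite[Proposition 5.4.5]{KS}.
Its direct image along $G$ is an equivariant sheaf $P$, and it agrees with the direct image along $G_c$.
A $G$-equivariant microsheaf on $\tilde L$ is determined by its $G_c$-equivariant restriction to $\{\xi=0\}$.
By (S4), the microlocalization of $P$ near $\pi^{-1}(s)$ is therefore $C^*(G_c)\otimes\cG\otimes q_*\kk$.
This contains $\cG\otimes q_*\kk$ as a summand.
\end{proof}

\end{document}
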